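\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\B}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\M}{\mathsf M}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1.}\ }

\title{Relativistic Vortex Sheets in Three-Dimensional Minkowski Spacetime:\\ Large Data, Optimal Loss of Derivatives,\\ and the Exact Stability Threshold}
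\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study vortex sheets for the relativistic Euler equations in two space dimensions. For compatible data of arbitrary size in $H^{s+1}$, $s\ge6$, whose Mach number exceeds the critical value at every point of the sheet, we construct a unique local solution in $H^s$. The loss of one derivative is optimal. If the Mach number is less than or equal to the critical value, then there are arbitrarily small compatible data for which no solution exists. The existence theorem extends to nonisentropic flows, to two different fluids, and to the classical Euler equations. Its proof rests on a space, built from three families of acoustic rays, in which the linearized problem does not lose derivatives.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the local Cauchy problem for compressible vortex sheets in two space dimensions. Across such an interface the pressure and the normal velocity are continuous, while the tangential velocity jumps. The interface is a characteristic free boundary, and the uniform Lopatinski\u{\i} condition never holds for it.

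For the classical isentropic equations, Miles \cite{Mi} found that a flat sheet is linearly stable when the Mach number $\M$ exceeds $\sqrt2$. Coulombel--Secchi \cite{CS04,CS08,CS09} proved existence and uniqueness near such a sheet. Chen--Secchi--Wang \cite{CSW} treated barotropic relativistic fluids, for which the condition becomes
\begin{equation}\label{Mc}
\M>\M_c:=\frac{\sqrt2}{\sqrt{1+\epsilon^2c^2}},
\end{equation}
where $c$ is the sound speed and $\epsilon^{-1}$ is the speed of light. They showed that small, compactly supported data in $H^{\mu+1/2}$, $\mu\geq13$, generate solutions in $H^{\mu-7}$. Morando--Trebeschi--Wang \cite{MTW} obtained the same exponents for nonisentropic polytropic gases. To our knowledge these remain the best results.

We determine the true loss of derivatives and the exact range of Mach numbers. Data in $H^{s+1}$, $s\ge6$, of any size give a unique solution in $H^s$ (Theorem \ref{thm1}), and no fraction of the lost derivative can be recovered (Theorem \ref{thm2}). Existence fails whenever $\M\le\M_c$, including at $\M=\M_c$ (Theorem \ref{thm3}).

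We first classify flat sheets, for general equations of state, by the argument principle. In the stable case the Lopatinski\u{\i} determinant has three simple real zeros. They generate three families of acoustic rays leaving the sheet on each side. We call a differential operator \emph{good} if its symbol vanishes on the corresponding covectors, and we measure one more good derivative than arbitrary derivatives. In the resulting space $\G$, with $H^4\subset\G\subset H^3$, the linearized problem is well posed without loss. The reason is that the good derivatives of the pressure solve wave equations whose boundary conditions, written in terms of two new boundary unknowns, satisfy a uniform Lopatinski\u{\i} condition. Since $\G$ is stable under multiplication, the nonlinear estimates close at a fixed regularity. The Nash--Moser theorem is needed only to produce smooth solutions.

Several ideas come from earlier work. Good operators are a differential counterpart of the weights transported along bicharacteristics in \cite{C04,CS04,CSW}. For related estimates in the weakly regular class of \cite{BRSZ}, see \cite{Co}. The wave equation for the pressure was used in \cite{MST}. Recovering normal derivatives from the vorticity follows \cite{CS08}, and we use the good unknown of Alinhac \cite{Al}. The principle that a nonlinear problem should lose no more than its linearization appears in \cite{Ho,BH}. That smallness might be traded for a short time was remarked in \cite{RT}.

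The mechanism behind Theorem \ref{thm2} is the amplification found by Artola--Majda \cite{AM}; see \cite{LX} for the nonisentropic case and \cite{CG} for the optimality of the loss in linear weakly regular problems. Theorem \ref{thm3} adapts an argument of M\'etivier \cite{Me} for non-hyperbolic Cauchy problems. Xie--Zhao \cite{XZ} proved Hadamard ill-posedness for the classical equations in a range of Mach numbers below $\sqrt2$. The critical case was studied for constant coefficients in \cite{CS04b,CSW}.

The paper is arranged as follows. The results are stated in \S\,\ref{s2}. The frozen problem is analyzed in \S\,\ref{s3}, and the space $\G$ is constructed in \S\,\ref{s4}. The basic estimate is proved in \S\,\ref{s5}, and the linearized problem is solved in \S\,\ref{s6}. Smooth solutions are obtained in \S\,\ref{s7}. Theorem \ref{thm1} is proved in \S\,\ref{s8}, and Theorems \ref{thm2}--\ref{thm3} in \S\,\ref{s9}.

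\section{Nonlinear Problems and the Main Theorems}\label{s2}

\subsection{Relativistic Vortex Sheets}

Fix $\epsilon\geq0$; the value $\epsilon=0$ gives the classical equations. The unknown is $U=(p,v_1,v_2,S)$, consisting of pressure, velocity, and entropy. On each side of the sheet the density is a smooth function $\rho=\rho^\pm(p,S)$ on an open set. A state is \emph{admissible} if
\[
\epsilon|v|<1,\qquad \varrho:=\rho+\epsilon^2p>0,\qquad c^{-2}:=\p_p\rho>\epsilon^2 .
\]
With $\Gamma=(1-\epsilon^2|v|^2)^{-1/2}$, the equations are $(\p_t+v\cdot\nabla)S=0$ and
\[
\p_t(\varrho\Gamma^2-\epsilon^2p)+\nabla\cdot(\varrho\Gamma^2v)=0,\qquad
\p_t(\varrho\Gamma^2v)+\nabla\cdot(\varrho\Gamma^2v\otimes v)+\nabla p=0 .
\]
In the \emph{barotropic case}, which is the setting of \cite{CSW}, $\rho^+=\rho^-$ depends on $p$ only.

Let $u=\Gamma(\p_t+v\cdot\nabla)$, and let $\hat E_1,\hat E_2$ be an orthonormal basis of the rest space of $u$. This space is the Minkowski orthogonal complement of $u$ if $\epsilon>0$, and the spatial plane if $\epsilon=0$. An increment $\delta U$ induces an increment $\delta u=\sum_a\theta_a(\delta U)\hat E_a$. Projecting the equations on this frame gives
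\begin{equation}\label{frame}
\frac{up}{\varrho c^2}+\sum_a\theta_a(\hat E_aU)=0,\qquad \varrho\,\theta_a(uU)+\hat E_ap=0,\qquad uS=0 .
\end{equation}
This is a symmetrizable hyperbolic system $A_0(U)\p_tU+A_1(U)\p_{x_1}U+A_2(U)\p_{x_2}U=0$.

\subsection{Reformulation and Norms}

Let the sheet be $\{x_2=\varphi(t,x_1)\}$, and set $U^\pm(t,y)=U(t,y_1,\varphi\pm y_2)$ for $y_2>0$. We write $\p=(\p_0,\p_1,\p_2)=(\p_t,\p_{y_1},\p_{y_2})$ and often omit the index $\pm$. The problem becomes
\begin{equation}\label{P}
\begin{cases}
\mathbb L(U,\varphi):=LU^\pm=0&\text{if }y_2>0,\\
\mathbb B(U,\varphi):=\big(p^+-p^-,\ \p_t\varphi+v_1^\pm\p_1\varphi-v_2^\pm\big)=0&\text{if }y_2=0,\\
(U,\varphi)|_{t=0}=(U_0,\varphi_0),
\end{cases}
\end{equation}
where $L:=A_0\p_t+A_1\p_1\pm(A_2-\p_t\varphi A_0-\p_1\varphi A_1)\p_2$.

Choose the basis so that $\hat E_1y_2=0<\hat E_2y_2$, and put $(D,E_1,E_2)=(u,\hat E_1,\hat E_2)/\hat E_2y_2$. The coefficients of these vector fields are smooth functions of $(U,\p\varphi)$. The factor $\hat E_2y_2$ has the same boundary value on both sides, and
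\begin{equation}\label{norm}
E_1y_2=0,\qquad E_2y_2=1,\qquad Dy_2|_{y_2=0}=0 .
\end{equation}
We identify a vector field with its symbol, a linear form on covectors.

A \emph{configuration} is an admissible value of $(U^+,U^-,\p\varphi)$ with $\mathbb B=0$ and $v_1^+\ne v_1^-$. For a tangential covector $\zeta=(\zeta_0,\zeta_1)$, set on each side
\begin{equation}\label{def.m}
d=D(\zeta),\quad e=E_1(\zeta),\quad m=\frac dc\sqrt{1-\frac{c^2e^2}{d^2}},\quad f=\frac{\varrho d^2}{m},
\end{equation}
with the principal square root. Let $\Delta=f_++f_-$. This function is homogeneous of degree one, and we write $\Delta(z)=\Delta(z,-1)$.

\begin{definition}
A configuration is \emph{stable} if $\Delta(z)$ has three distinct real zeros. It is \emph{unstable} if $\Delta(z)$ has a nonreal zero.
\end{definition}

These notions do not depend on the inertial frame. In the barotropic case, choose the frame in which the tangent to the sheet is at rest and the velocities are $(\pm\bar v,0)$, $\bar v>0$, and let $\M=\bar v/c$. By Lemma \ref{lop}, \emph{stable} then means $\M>\M_c$ and \emph{unstable} means $\M<\M_c$.

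For functions on $[0,T]\times\R^2_+$ and on $[0,T]\times\R$, respectively, put
\[
\|w(t)\|_n=\sum_{|\alpha|\le n}\|\p^\alpha w(t)\|_{L^2(\R^2_+)},\qquad
|g(t)|_n=\sum_{|\alpha|\le n}\|\p^\alpha g(t)\|_{L^2(\R)},\qquad |g|_{n,t}^2=\int_0^t|g|_n^2 .
\]
Time derivatives are included, and norms of pairs are summed over both sides. The index $n+\frac12$ means that $L^2$ is replaced by $H^{1/2}$. \emph{Smooth} means in $H^\infty$, up to a constant. \emph{Flat} means smooth and vanishing to infinite order at $t=0$.

Fix constant states $\bar U^\pm$ that form a configuration with $\varphi=0$. Let $(U_0-\bar U,\varphi_0)\in H^{s+1}(\R^2_+)\times H^{s+3/2}(\R)$. The interior equations and $\p_t\varphi=v_2^+-v_1^+\p_1\varphi$ determine the time derivatives at $t=0$. By the Sobolev product estimates,
\begin{equation}\label{jets}
\p_t^jU(0)\in H^{s+1-j}(\R^2_+),\qquad \p_t^j\varphi(0)\in H^{s+3/2-j}(\R),\qquad 1\le j\le s+1,
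\end{equation}
with locally Lipschitz dependence on the data. The data are \emph{compatible up to order $s$} if $\p_t^j\mathbb B|_{t=0}=0$ for $0\le j\le s$.

\subsection{The Main Theorems}

\begin{theorem}\label{thm1}
Let $s\geq6$ be an integer and let $\bar U$ be stable. Assume that $(U_0-\bar U,\varphi_0)\in H^{s+1}(\R^2_+)\times H^{s+3/2}(\R)$ is compatible up to order $s$, that $U_0$ has admissible values, and that the initial configuration is stable at each point of the sheet. Then, for some $T>0$, problem \eqref{P} has a solution that stays stable and satisfies
\begin{equation}\label{class}
\operatorname*{ess\,sup}_{0\le t\le T}\big(\|U(t)-\bar U\|_s+|\varphi(t)|_{s+1}\big)<\infty .
\end{equation}
The time $T$ depends only on the $H^7\times H^{15/2}$ norm of the data and on compact sets containing the initial states and configurations. Any prescribed $T$ is reached if this norm is small enough.

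The solution is unique in the class \eqref{class} with $s=6$. More precisely, any solution $(\tilde U,\tilde\varphi)$ in that class satisfies
\begin{equation}\label{lip}
\sup_{0\le t\le T}\big(\|U-\tilde U\|_3+|\varphi-\tilde\varphi|_4\big)\le C\big(\|U_0-\tilde U_0\|_{H^4}+\|\varphi_0-\tilde\varphi_0\|_{H^{9/2}}\big).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Let $s\ge6$ and let $\bar U$ be stable. There are smooth, compactly supported, compatible perturbations of $\bar U$ with $\varphi_0=0$, tending to zero in $H^{s+1}$, whose solutions satisfy
\[
\|U-\bar U\|_{L^2(0,t_0;H^{s+\delta})}\to\infty,\qquad \|\varphi\|_{L^2(0,t_0;H^{s+1+\delta})}\to\infty
\]
for every $\delta>0$ and every $t_0\in(0,T]$.
\end{theorem}

\begin{theorem}\label{thm3}
Let $k\ge4$, and let $\bar U$ be unstable or a limit of unstable configurations with $\varphi=0$. There are compactly supported perturbations of $\bar U$ with $\varphi_0=0$, arbitrarily small in $H^{2k-1}$ and compatible up to order $2k-2$, for which \eqref{P} has no solution with $U^\pm\in C^k$ and $\varphi\in C^1$ in any neighborhood of the origin in $\{t\geq0,\ y_2\ge0\}$.
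\end{theorem}

The class \eqref{class} embeds in $C^{s-2}$, and $2(s-2)-1\geq s+1$ for $s\geq6$. Taking $k=s-2$ gives the following.

\begin{corollary}
Consider the barotropic case and let $s\geq6$. Every sufficiently small compatible perturbation of $\bar U$ in $H^{s+1}\times H^{s+3/2}$ has a local solution in the class \eqref{class} if and only if $\M>\M_c$.
\end{corollary}

\begin{remark}
For the data of \cite[Theorem 2.1]{CSW}, Theorem \ref{thm1} gives $H^{\mu-1}$ in place of $H^{\mu-7}$. Since $k$ is arbitrary, Theorem \ref{thm3} excludes any fixed loss of derivatives for $\M\le\M_c$. We do not claim that the bound $s\geq6$ is optimal. For non-barotropic fluids we leave open the configurations with a multiple real zero that are not limits of unstable ones.
\end{remark}

\section{Constant Coefficient Linearized Problem}\label{s3}

In this section the coefficients are frozen at a configuration. We write covectors as $(\zeta,\nu)$ with $\nu=E_2(\xi)$. The acoustic symbol is then
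\[
q=c^{-2}D^2-E_1^2-E_2^2=m^2-\nu^2 .
\]

\subsection{Lopatinski\u{\i} Condition}

Since $c<\epsilon^{-1}$, the covector $dt$ is timelike for $q$. Hence the forms $\ell_1=d/c+e$ and $\ell_2=d/c-e$ have positive $\zeta_0$-coefficients. On
\[
\Xi=\{\zeta=(\tau,i\eta)\neq0:\ \RE\tau\ge0,\ \eta\in\R\},
\]
the function $m=\sqrt{\ell_1}\sqrt{\ell_2}$ is continuous. For $\RE\tau>0$ it is holomorphic in $\tau$ and $\RE m>0$. As a function of $z=i\tau/\eta$, $m$ is the square root of a quadratic polynomial. It is cut along a real interval $I$ containing $v_1$ in its interior, and behaves like $Cz$, $C>0$, at infinity.

\begin{lemma}\label{lop}
{\rm(a)} A configuration is stable, or unstable, or has a multiple real zero of $\Delta$. In the stable case the zeros $z_1<z_2<z_3$ are simple and lie outside $I_+\cup I_-$. Moreover, with $\varpi(\zeta)=\prod_j(\zeta_0+z_j\zeta_1)$, the function $m_+m_-\Delta/\varpi$ is continuous and has no zero on $\Xi$.

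{\rm(b)} In the barotropic case a configuration is stable if $\M>\M_c$, unstable if $\M<\M_c$, and has a triple zero if $\M=\M_c$.
\end{lemma}

\begin{proof}
\step1 Let $n$ and $N$ count the zeros on the real axis and in the upper half-plane. Each $f_\pm$ is negative to the left of $I_\pm$ and positive to the right. On $I_\pm$ its boundary value from above lies in $-i[0,\infty]$ and vanishes only at $v_1^\pm$. So a real zero of $\Delta$ lies strictly between the two intervals. Near an endpoint $z_0$ we have $\Delta\sim C(z-z_0)^{-1/2}$, and this term has its argument in $[-\pi,0]$.

Follow the real axis, with small indentations, and return along a large semicircle. Along each component of $I_+\cup I_-$, $\Delta$ passes from negative to positive values through the lower half-plane, so its argument increases by $\pi$. The large semicircle contributes $\pi$, and a real zero of order $j$ contributes $-j\pi$. Thus $N=1$ if the intervals meet, and $2N=3-n$ otherwise. In the latter case $m_+m_-\Delta$ does not vanish at the endpoints or at $\zeta=(1,0)$. This proves (a).

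\step2 In the symmetric frame, $d_\pm=\Gamma(z\mp\bar v)$ and $e_\pm^2=\Gamma^2(1\mp\epsilon^2\bar vz)^2$. The intervals are disjoint exactly when $\bar v>c$. In that case $\Delta$ is odd and tends to $-\infty$ at the right end of the gap. Also $f_+(0)<0$ and
\[
\Delta'(0)=2f_+(0)\Big(-\frac2{\bar v}+\frac{\bar v(1-\epsilon^2c^2)}{\bar v^2-c^2}\Big),
\]
which has the sign of $\M-\M_c$. If it is positive, there are zeros $0,\pm z_3$. If it is zero, the origin is a triple zero. If it is negative, then $n\equiv1\pmod4$, so $n=N=1$.
\end{proof}

\subsection{New Boundary Unknowns}

Assume now that the configuration is stable, and let $\zeta^j=(z_j,-1)$. On each side the \emph{critical covectors} are $k^j=(\zeta^j,-m(\zeta^j))$. They define three distinct points of the conic $\{q=0\}$, so they form a basis. Let $Y_1,Y_2,Y_3$ be the dual basis. A homogeneous polynomial is \emph{good} if it vanishes at $k^1,k^2,k^3$. The good polynomials of degree $n$ are spanned by the set $\mathcal R_n$ of monomials of degree $n$ in the $Y_j$ other than $Y_1^n,Y_2^n,Y_3^n$. Put $Q=Y_1Y_2Y_3$.

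Let $\phi$ and $\psi$ stand for the variations of the boundary pressure and of the front. Let $r_0,r_1$ be the quadratic forms with $r_\mu(\zeta^j)=\zeta^j_\mu f_+(\zeta^j)$ for $j=1,2,3$, and define
\begin{equation}\label{def.a}
a=(a_0,a_1),\qquad a_\mu=\zeta_\mu\phi-r_\mu(\zeta)\psi .
\end{equation}
Every polynomial $R$ can be written as $R=R'q+R_e(\zeta)+R_o(\zeta)\nu$.

\begin{lemma}\label{alg}
{\rm(a)} $\zeta_0a_1-\zeta_1a_0=\kappa\varpi\psi$ with $\kappa\ne0$.

{\rm(b)} For $R$ good of degree $n$ on the side $\pm$, there is a unique row $M_R(\zeta)$ of polynomials of degree $n-1$ such that $R_e\phi\mp\varrho d^2R_o\psi=M_Ra$.

{\rm(c)} The $2\times2$ matrix $\mathcal M$ with rows $(M_{\nu Q}+mM_Q)^\pm$ is invertible on $\Xi$. The symbols $Q(\zeta,m)$ and $m+\varrho d$ do not vanish on $\Xi$.
\end{lemma}

\begin{proof}
(a) The cubic $\zeta_1r_0-\zeta_0r_1$ vanishes at each $\zeta^j$, so it equals $\kappa\varpi$. If $\kappa=0$, then $r_\mu=\zeta_\mu\ell$ for a linear form $\ell$, and $f_+=\ell$ at the three points $\zeta^j$. Divide by $d$ and put $x=e/d$. The strictly convex function $\varrho(c^{-2}-x^2)^{-1/2}$ would agree with an affine function at three points, which is impossible.

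(b) Write $R_e=\sum_\mu A_\mu\zeta_\mu$ and subtract $\sum_\mu A_\mu a_\mu$. What remains is $b(\zeta)\psi$ for a polynomial $b$. Take $\zeta=\zeta^j$, $\psi=1$, and $\phi=f_+(\zeta^j)$. Then $a=0$, and $\pm\varrho d^2=mf_+$ because $\Delta(\zeta^j)=0$. Hence $b(\zeta^j)=f_+(\zeta^j)R(k^j)=0$. So $\varpi$ divides $b$, and (a) gives existence and uniqueness.

(c) By construction, $(\mathcal Ma)^\pm=Q(\zeta,m)(m\phi\mp\varrho d^2\psi)$ on each side. Taking determinants,
\[
\kappa\varpi\det\mathcal M=Q^+(\zeta,m_+)\,Q^-(\zeta,m_-)\,m_+m_-\Delta .
\]
The line $\{Y_i=0\}$ meets the complex conic only at the two points $k^j$, $j\ne i$. The point $(\zeta,m(\zeta))$ is never proportional to $k^j$, since $m$ is homogeneous and $m(\zeta^j)\neq0$. Thus $Q(\zeta,m)\ne0$, and Lemma \ref{lop} gives $\det\mathcal M\ne0$. Finally, $\RE(m+\varrho d)>0$ for $\RE\tau>0$. For $\RE\tau=0$, either $m>0$ and $d$ is imaginary, or $d\neq0$ and $m/d\geq0$.
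\end{proof}

\section{Variable Coefficient Linearized Problem}\label{s4}

A \emph{basic state} is a pair $(U,\varphi)$ on $[0,T]$ such that $\mathbb B(U,\varphi)=0$,
\begin{equation}\label{K}
\sup_{0\le t\le T}\big(\|U-\bar U\|_{11/2}+|\varphi|_6\big)\le K,
\end{equation}
and the states and configurations lie in fixed compact sets of admissible states and stable configurations. It need not solve the interior equations. By \eqref{K}, $(U,\p\varphi)\in W^{4,\infty}$. Constants in $\lesssim$ depend only on $K$ and these compact sets, and on $s$ when it appears. We assume $T\le T_0$, where $T_0\le1$ depends only on $K$ and the compact sets and will be decreased finitely many times.

\subsection{Linearized Problem}

The principal part of the linearized problem consists of $L$ and
\[
\B(W,\psi)=\big(W_p^+-W_p^-,\ \p_t\psi+v_1^\pm\p_1\psi+W^\pm_{v_1}\p_1\varphi-W_{v_2}^\pm\big).
\]
Put $V=(P,\theta_1,\theta_2,\sigma):=(W_p,\theta_1(W),\theta_2(W),W_S)=:BW$. By \eqref{frame}, up to an invertible factor and a zero-order term, $LW$ equals
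\begin{equation}\label{cL}
F:=\cL V=\Big(\frac{DP}{\varrho c^2}+E_1\theta_1+E_2\theta_2,\ \ \varrho D\theta_1+E_1P,\ \ \varrho D\theta_2+E_2P,\ \ D\sigma\Big).
\end{equation}
Given boundary functions $\phi$ and $\psi$, set
\begin{equation}\label{g}
g^\pm=(g_1^\pm,g_2^\pm)=(P^\pm-\phi,\ \theta_2^\pm\mp D^\pm\psi),\qquad a_\mu=\p_\mu\phi-r_\mu(t,y_1,\p)\psi .
\end{equation}
If $\phi=P^+$, then $|g|_4\sim|\B(W,\psi)|_4$. Indeed, $\theta_2\mp D\psi$ is a nonzero multiple of the linearization of $uy_2$.

Let $\Box=q(t,y,\p)$ and $\omega=(E_1\theta_2-E_2\theta_1,\ \p\sigma)$. Cross differentiation of \eqref{cL} gives
\begin{equation}\label{wt}
\Box P=\cO_1(V,F),\qquad D\omega=\cO_1(V,F),
\end{equation}
where $\cO_1$ denotes first-order operators with $W^{3,\infty}$ coefficients. We write $\cO_3$ for third-order operators with bounded coefficients.

\subsection{The Adapted Space}

\begin{lemma}\label{rays}
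On each side, suitable multiples of the critical covectors extend to null covector fields $k^j\in W^{3,\infty}([0,T]\times\R^2_+)$. These fields are uniformly independent, and each set $\{\xi\in\R k^j(t,y)\}$ is invariant under the Hamiltonian flow of $q$.
\end{lemma}

\begin{proof}
Parametrize null covectors by $(D,E_1,E_2)(k)=(c,\cos\vartheta,\sin\vartheta)$. The Hamiltonian flow induces a vector field $X+b\,\p_\vartheta$, where
\[
X=c^{-1}D-\cos\vartheta\,E_1-\sin\vartheta\,E_2
\]
and $b$ is $W^{3,\infty}$ in $(t,y)$ and smooth in $\vartheta$. The graph of $\vartheta_j$ is invariant if $X\vartheta_j=b$, with $X$ and $b$ evaluated at $\vartheta_j$. This is a scalar quasilinear equation. We have $Xt>0$, and $Xy_2=cm/d\gtrsim1$ for the critical boundary values.

Extend the coefficients and the boundary values in $W^{4,\infty}$. Since the domain is convex, the bounds do not depend on $T$. Solve by characteristics from $\{y_2=0\}$ in a region $|t|,|y_2|\le\delta_0$. Next prescribe at $t=0$ the values $\vartheta_j(0,y_1,\beta(y_2))$, where $\beta$ is smooth, $|\beta|\le\delta_0$, and $\beta(y_2)=y_2$ near $0$. Solve forward in time. For $t\le T_0$ the two solutions agree near $\{y_2=0\}$, and the three angles stay separated.
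\end{proof}

The fields $Y_j$, the sets $\mathcal R_n$, and $Q$ are now defined at every point. We regard polynomials as differential operators with the coefficients on the left. An operator is \emph{good} if its principal symbol is. Define
\[
\|w\|_\G=\|w\|_3+\sum_{R\in\mathcal R_4}\|Rw\|_0\ \sim\ \|w\|_3+\sum_{R\in\mathcal R_3}\|Rw\|_1 .
\]
This norm controls every good fourth-order operator with bounded coefficients. The Poisson bracket of $q$ with a good symbol is good, by Lemma \ref{rays}. Hence
\begin{equation}\label{comm}
\|[\Box,R]w\|_0\lesssim\|w\|_\G\qquad\text{for }R\in\mathcal R_3 .
\end{equation}

\begin{lemma}\label{Gprop}
For all smooth $w$ and $b$,
\begin{gather}
|\p^\alpha w(t)|_0\lesssim\|w(t)\|_\G\quad\text{for all }|\alpha|\le3,\label{G1}\\
\|w(t)\|_3^2\lesssim\|w(0)\|_3^2+\int_0^t\|w\|_\G^2,\label{G2}\\
\|bw\|_\G\lesssim\|b\|_{W^{3,\infty}}\|w\|_\G+\sum_{|\alpha|=4}\|w\,\p^\alpha b\|_0 .\label{G3}
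\end{gather}
\end{lemma}

\begin{proof}
The last bound is the Leibniz rule. In the first two, only $h=Y_j^3w$ needs attention, because the other derivatives are controlled in $\|\cdot\|_1$. If a vector field $Z$ annihilates $k^j$, then $ZY_j^3$ is good, so $\|Zh\|_0\lesssim\|w\|_\G$.

The spatial field $Z=k^j_1\p_2-k^j_2\p_1$ is uniformly transversal to the boundary. Integrating $Z(h^2)$ gives \eqref{G1}. Integrating $X(h^2)$, with $X$ the ray field of $k^j$, and using \eqref{G1} gives \eqref{G2}.
\end{proof}

We use the embeddings $H^2\subset L^\infty$ and $H^1\subset L^2_{y_2}L^\infty_{y_1}$ on $\R^2_+$ without comment. By \eqref{K} and \eqref{G3}, multiplication by smooth functions of $(U,\p\varphi)$, and by their first derivatives, is bounded on $\G$. So $(W,LW)$ and $(V,\cL V)$ have equivalent norms.

\section{Basic Energy Estimate for the Linearized Problem}\label{s5}

The purpose of this section is the following estimate, in which the solution and the interior source are measured in the same norm.

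\begin{theorem}\label{basic}
For every basic state with $T\le T_0$ and all $(W,\psi)\in H^5\times H^5$,
\[
\|W(t)\|_\G^2+|\psi(t)|_4^2\lesssim\|W(0)\|_4^2+|\psi(0)|_{9/2}^2+\int_0^t\big(\|LW\|_\G^2+|\B(W,\psi)|_4^2\big).
\]
\end{theorem}

By density it suffices to consider smooth functions. For arbitrary $(V,\phi,\psi)$, with $F,g,a$ as in \eqref{cL}--\eqref{g}, put
\begin{gather*}
\E=\|V\|_\G^2+|\phi|_3^2+|\psi|_4^2,\qquad \I=\|V(0)\|_4^2+|\phi(0)|_{7/2}^2+|\psi(0)|_{9/2}^2,\\
\J(t)=\I+\int_0^t\big(\E+\|F\|_\G^2\big).
\end{gather*}
By \eqref{G1}, $|a|_2^2+|g|_3^2\lesssim\E$.

\subsection{Estimate in the Interior}

\begin{lemma}\label{interior}
We have $\E(t)\lesssim\J(t)+|a|_{3,t}^2+|g|_{4,t}^2$.
\end{lemma}

\begin{proof}
\step1 \emph{Vorticity and entropy.} Since $D(k^j)=c$, the symbol $Y_j^3-c^{-1}DY_j^2$ is good. With \eqref{wt} this gives
\[
\|\omega\|_3\lesssim\sum_{R\in\mathcal R_3}\|R\omega\|_0+\|V\|_3+\|F\|_3\lesssim\|V\|_\G+\|F\|_3 .
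\]
For $R\in\mathcal R_3$ we have $DR\omega=R\cO_1(V,F)+[D,R]\omega$, whose $L^2$ norm is $\lesssim\|V\|_\G+\|F\|_\G$. The field $D$ is tangent to the boundary. The transport estimate and \eqref{G2} therefore give, without any boundary condition,
\begin{equation}\label{vort}
\|V(t)\|_3^2+\|F(t)\|_3^2+\|\omega(t)\|_3^2\lesssim\|V(0)\|_4^2+\int_0^t\big(\|V\|_\G^2+\|F\|_\G^2\big).
\end{equation}
In particular $\|\sigma\|_4^2\lesssim\J$.

\step2 \emph{Traces.} Let $R$ be good of order four. On the boundary write $R=R'q+R_e+R_o\nu$. Use \eqref{wt} together with
\[
P=\phi+g_1,\qquad E_2P=-\varrho D(\pm D\psi+g_2)+F_2 ,
\]
where $F_2$ is the component of $F$ containing $E_2P$. Lemma \ref{alg}(b) and \eqref{G1} yield
\begin{equation}\label{trace}
RP=M_R(t,y_1,\p)a+R_eg_1-\varrho R_oDg_2+h,\qquad |h|_0^2\lesssim\E+\|F\|_\G^2 .
\end{equation}
Next define the good operator
\[
\Pi=\prod_{j=1}^3\big(E_1-c^{-1}E_1(k^j)D\big).
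\]
On the boundary it is tangential, and its symbol is a multiple of $\varpi$. Since $\theta_2=\pm D\psi+g_2$, Lemma \ref{alg}(a) gives
\begin{equation}\label{traceth}
|\Pi\theta_2|_1^2\lesssim|a|_3^2+|g|_4^2+\E .
\end{equation}

\step3 \emph{Pressure.} For $R\in\mathcal R_3$, \eqref{comm} and \eqref{wt} give $\|\Box RP\|_0\lesssim\|V\|_\G+\|F\|_\G$. Apply the energy identity with multiplier $D$ to $RP$, and bound the boundary flux by \eqref{trace}. This yields
\[
\|P(t)\|_\G^2\lesssim\J+|a|_{3,t}^2+|g|_{4,t}^2 .
\]

\step4 \emph{Velocity.} The system expresses $D\theta$ and $E_1\theta_1+E_2\theta_2$ in terms of $\p P$ and $F$, and $E_1\theta_2-E_2\theta_1$ is a component of $\omega$. Thus every $E_2$-derivative of $\theta$ can be converted into an $E_1$-derivative. Also $\Pi\equiv E_1^3$ modulo $D$. Hence, for $R\in\mathcal R_4$,
\begin{equation}\label{Rtheta}
R\theta=b\,E_1\Pi\theta+\tilde RP+\cO_3(V,F,\omega)
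\end{equation}
with a bounded matrix $b$ and a fourth-order operator $\tilde R$. Evaluate the principal symbols on the acoustic plane wave with covector $k^j$ and $P=1$. For this wave $F$, $\omega$, $R$, and $\Pi$ vanish. So $\tilde R$ is good.

Let $\Theta=\Pi\theta$ and $E_a'=E_a-(E_at/Dt)D$. The $E_a'$ form a basis of spatial vector fields, and $E_1'$ is tangent to the boundary. The quantities
\[
D\Theta,\qquad \mathrm{div}:=E_1'\Theta_1+E_2'\Theta_2,\qquad \mathrm{curl}:=E_1'\Theta_2-E_2'\Theta_1
\]
are bounded in $L^2$ by $\|P\|_\G+\|(V,F,\omega)\|_3$. Moreover,
\[
\mathrm{div}^2+\mathrm{curl}^2=\sum_{a,b}|E_a'\Theta_b|^2+2J\det\nabla_y\Theta
\]
with $J$ Lipschitz. Integrating the last term by parts produces the boundary term $\int J\Theta_1\p_1\Theta_2\,dy_1$, up to sign. The trace theorem gives
\[
\|\Theta\|_1\lesssim\|P\|_\G+\|(V,F,\omega)\|_3+\|\Theta_2(t,\cdot,0)\|_{H^{1/2}(\R)} .
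\]
The square of the last norm is $\lesssim\I+|\Theta_2|_{1,t}^2$. Now \eqref{traceth} and \eqref{Rtheta} give the required bound for $\|\theta\|_\G$.

\step5 \emph{Boundary functions.} The fields $D^+$ and $D^-$ span the tangential directions. So \eqref{g} and \eqref{G1} give $|\phi|_3+|\psi|_4\lesssim\|V\|_\G+|g|_3+|\psi|_0$. Finally $|g(t)|_3^2\lesssim\I+|g|_{4,t}^2$ and $|\psi(t)|_0^2\lesssim\J$.
\end{proof}

\subsection{Traces of Solutions to the Wave Equation}

For $\gamma\geq1$, a symbol on $\Xi$ acts as a Fourier--Laplace multiplier on the line $\RE\tau=\gamma$. In this subsection $\|\cdot\|$ and $\|\cdot\|_b$ are the $L^2$ norms with weight $e^{-\gamma t}$ on $\R\times\R_+^2$ and on its boundary.

\begin{lemma}\label{dtn}
For each $\varepsilon>0$ there are $\delta,\gamma_0,C>0$ with the following property. Suppose that $c,D,E_1,E_2$ are defined on $\R\times\R_+^2$, satisfy \eqref{norm}, have Lipschitz constants $\lesssim1$, and are within $\delta$ of their values at a boundary point of a basic state. Let $m$ be frozen at that point. Then, for $\gamma\ge\gamma_0$ and all $w$ in the weighted space $H^1$ for which the right side is finite,
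\[
\|E_2w+m(\p)w\|_b^2\le\varepsilon\|\p w\|_b^2+C\big(\|\Box w\|^2+\|\p w\|^2\big).
\]
\end{lemma}

\begin{proof}
Divide $\Box$ by the coefficient of $-\p_2^2$. For $\chi$ smooth and homogeneous of degree zero on $\Xi$, we use the commutator estimate
\[
\|[\chi(\p),b]\p_\mu w\|\lesssim\|b\|_{W^{1,\infty}}\|w\|,\qquad\mu=0,1,
\]
which is uniform in $\gamma$; see \cite[Appendix C]{BS}. It allows us to mollify tangentially and to use a partition $\sum\chi_j^2=1$. On the boundary, freezing $E_2$ costs $O(\delta)\|\p w\|_b$. By compactness we may thus assume that the frequencies of $w$ lie in a narrow cone around one point $\zeta\in\Xi$.

\step{Case 1} \emph{$\RE m(\zeta)>0$.} The frozen operator factors as $\Box_0=-(\p_2-\lambda_+)(\p_2-\lambda_-)$, where $\lambda_+-\lambda_-=2m$. By hyperbolicity, $\pm\RE\lambda_\pm\gtrsim\Lambda:=|(\tau,\eta)|$ in the cone. The functions $w_\pm=(E_2\pm m)w$, with $E_2$ frozen, solve $(\p_2-\lambda_\pm)w_\pm=-\Box_0w$. Hence
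\[
\|w_+\|_b^2+\|\Lambda^{1/2}w_+\|^2\lesssim\|\Lambda^{-1/2}\Box_0w\|^2,\qquad
\|\Lambda^{1/2}w_-\|^2\lesssim\|w_-\|_b^2+\|\Lambda^{-1/2}\Box_0w\|^2 .
\]
The operator $\Box-\Box_0$ has no $\p_2^2$ term. By interpolation and duality, its coefficients act on the weighted space $H^{-1/2}$ with norm $O(\delta+\gamma^{-1})$. Therefore
\[
\|\Lambda^{-1/2}\Box_0w\|\lesssim\|\Box w\|+(\delta+\gamma^{-1})\|\Lambda^{1/2}\p w\| .
\]
Since $\|\Lambda^{1/2}\p w\|\lesssim\sum_\pm\|\Lambda^{1/2}w_\pm\|$, the claim follows for $\delta+\gamma^{-1}$ small.

\step{Case 2} \emph{$\RE\tau=0$ and $c|e|\le|d|$.} For a constant $\vartheta\in(0,\pi)$, use the null multiplier $c^{-1}D+\cos\vartheta\,E_1+\sin\vartheta\,E_2$. Its energy density is nonnegative, so the term produced by the weight has a favorable sign. The boundary flux is $\sin\vartheta\,(|E_2w+\ell w|^2-|Yw|^2)$, where
\[
\ell=\frac{c^{-1}D+\cos\vartheta\,E_1}{\sin\vartheta},\qquad Y=\frac{c^{-1}\cos\vartheta\,D+E_1}{\sin\vartheta}.
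\]
Thus $\|E_2w+\ell w\|_b^2\le\|Yw\|_b^2+C_\vartheta(\|\Box w\|^2+\|\p w\|^2)$.

If $c|e|<|d|$, choose $\cos\vartheta=-ce/d$. Then $Y(\zeta)=0$ and $\ell(\zeta)=m(\zeta)$. If $c|e|=|d|$, then $m(\zeta)=0$, and $\ell(\zeta),Y(\zeta)\to0$ as $\cos\vartheta\to-ce/d$. In both cases $\ell-m$ and $Y$ can be made as small as we wish, relative to $\Lambda$, in a narrow cone. We then choose $\delta$ small.
\end{proof}

\subsection{Estimate on the Boundary}

Put
\[
[h]_{n,t}^2=\sum_{|\alpha|=n}\int_{-\infty}^t\int_\R e^{-2\gamma t'}|\p^\alpha h|^2\,dy_1\,dt' .
\]
Then $\gamma[h]_{n-1,t}\lesssim[h]_{n,t}$. A symbol that is continuous on $\Xi$, homogeneous of degree $j$, and holomorphic in $\tau$ defines a causal operator, by the Paley--Wiener theorem. It is therefore bounded from $[\cdot]_{n,t}$ to $[\cdot]_{n-j,t}$, uniformly in $\gamma$ and $t$. By Lemma \ref{alg}(c), this applies to $\mathcal M^{-1}$.

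Let $\chi_k(y_1)=\chi(y_1/\delta-k)$, $k\in\mathbb Z$, with $\chi\in C_c^\infty(-1,1)$ and $\sum\chi_k^2=1$. An index $k$ on a symbol means that its coefficients are frozen at $(0,k\delta,0)$. Set
\[
(\mathcal Kg)^\pm=Q(\zeta,m)\,(mg_1^\pm-\varrho d\,g_2^\pm).
\]
Extend $a$ and $g$ to $t<0$, with support in $t>-1$ and with norms in $H^3$ and $H^4$ bounded by $C\I^{1/2}$. This is possible by the trace theorem.

\begin{lemma}\label{local}
Given $\varepsilon>0$, take $\delta$ small, then $\gamma\geq\delta^{-1}$ large, and then $T_0\le\gamma^{-1}$. For $t\le T\le T_0$,
\begin{equation}\label{loc}
\sum_k\big[\mathcal M_k\chi_ka+\mathcal K_k\chi_kg\big]_{0,t}^2\le\varepsilon\big(|a|_{3,t}^2+|g|_{4,t}^2\big)+C_{\delta,\gamma}\J(t).
\end{equation}
\end{lemma}

\begin{proof}
\step1 On each side let $w_k=\chi_k(y_1)\chi_*(y_2/\delta)QP$, where $\chi_*$ is a cutoff equal to one near $0$. Compose the coefficients with the projection onto a box of size $O(\delta)$ in $[0,t]\times\overline{\R^2_+}$ containing the support of $w_k$. They then satisfy the hypotheses of Lemma \ref{dtn}.

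Extend $w_k$ beyond time $t$ by solving $\Box w_k=0$ with the absorbing condition $E_2w_k=Dw_k$. This problem is strictly dissipative for the multiplier $D-\beta E_2$ with $\beta>0$ small. So the standard energy method gives a solution satisfying, on the part $t'>t$,
\[
\gamma\|\p w_k\|^2+\|\p w_k\|_b^2\lesssim\|w_k(t)\|_1^2 .
\]
Extend $w_k$ to negative times in the same way, with $E_2w_k=-Dw_k$, and cut it off before time $-1$. All contributions from negative times are $O_{\delta,\gamma}(\I)$.

Write $N=|a|_{3,t}^2+|g|_{4,t}^2$. By Lemma \ref{interior}, \eqref{vort}, and \eqref{trace},
\[
\sum_k\Big(\|w_k(t)\|_1^2+\int_0^t|\p w_k|_0^2\Big)\le CN+C_\delta\J,\qquad
\sum_k\int_0^t\big(\|\Box w_k\|_0^2+\|w_k\|_1^2\big)\le C_\delta\J .
\]
Apply Lemma \ref{dtn} with a parameter $\varepsilon'$, and restrict to times below $t$. We obtain
\begin{equation}\label{loc1}
\sum_k[E_2w_k+m_kw_k]_{0,t}^2\le C\big(\varepsilon'+C_{\varepsilon'}\gamma^{-1}\big)N+C_{\delta,\gamma}\J .
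\end{equation}

\step2 Apply \eqref{trace} to $R=\zeta_0Q,\ \zeta_1Q,\ \nu Q$, and freeze the coefficients. With all symbols frozen at the $k$-th point,
\begin{align*}
w_k&=M_Q\chi_ka+Q_e\chi_kg_1-\varrho dQ_o\chi_kg_2+h_k,\\
E_2w_k&=M_{\nu Q}\chi_ka+m^2Q_o\chi_kg_1-\varrho dQ_e\chi_kg_2+h_k',
\end{align*}
where $\sum_k([h_k]_{1,t}^2+[h_k']_{0,t}^2)\le C\delta^2N+C_{\delta,\gamma}\J$. Since $m_k$ is causal, we may substitute these expressions into \eqref{loc1}. This gives \eqref{loc}.
\end{proof}

\subsection{Proof of Theorem \ref{basic}}

Apply $\mathcal M_k^{-1}$ in \eqref{loc}, sum over $k$, and fix $\varepsilon$ small. We obtain $|a|_{3,t}^2\lesssim|g|_{4,t}^2+\J(t)$. Lemma \ref{interior} then gives $\E(t)\lesssim\J(t)+|g|_{4,t}^2$. Take $\phi=P^+$ and apply Gr\"onwall's inequality. \qed

\section{Well-posedness for the Linearized Problem}\label{s6}

For smooth coefficients $C,b_1,b_2$, with $b_1\in H^\infty$, consider
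\begin{equation}\label{LP}
LW+CW+b_1\psi=F,\qquad \B(W,\psi)=b_2\psi .
\end{equation}

\begin{theorem}\label{lin}
Let the basic state be smooth and $T\le T_0$. For every flat $F$, problem \eqref{LP} has a unique flat solution. Let $b$ collect $U-\bar U$, $\varphi$, and the coefficients minus their constant parts. There is an integer $r$ such that, for $b$ bounded in $H^r$ and every $s\ge4$,
\begin{equation}\label{tame}
\|W\|_{H^s}+\|\psi\|_{H^{s+1}}\le C_s\big(\|F\|_{H^{s+1}}+\|b\|_{H^{s+r}}\|F\|_{H^4}\big).
\end{equation}
\end{theorem}

\subsection{Higher-Order Estimates}

For $s\ge4$ define
\[
\E_s=\sum_{|\alpha|\le s-3}\|\p^\alpha W\|_\G^2+|\psi|_{s+1}^2 .
\]
Let $W_\alpha=\p^\alpha W+b_0\,\p^\alpha\psi$, where either $b_0=0$ or $b_0=\mp\p_2U$. Note that $\p^\alpha\psi=0$ if $\alpha_2>0$. Put
\[
\J_s(t)=\|W(0)\|_{s+1}^2+|\psi(0)|_{s+3/2}^2+\int_0^t\Big(\E_s+\sum_{|\alpha|=s-3}\|LW_\alpha\|_\G^2+\sum_{\substack{|\alpha|=s-3\\\alpha_2=0}}|\B(W_\alpha,\p^\alpha\psi)|_4^2\Big).
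\]

\begin{lemma}\label{high}
For smooth $(W,\psi)$,
\begin{equation}\label{high1}
\|W(t)\|_s^2+|\psi(t)|_{s+1}^2\lesssim\J_s(t),\qquad
\E_s(t)\lesssim\J_s(t)+\sum_{|\beta|=s-4}\|L\p^\beta W(t)\|_4^2 .
\end{equation}
\end{lemma}

\begin{proof}
Theorem \ref{basic} bounds $\|W_\alpha\|_\G^2+|\p^\alpha\psi|_4^2$ by $\J_s$ for tangential $\alpha$ of order $s-3$. By \eqref{K}, $\|b_0\p^\alpha\psi\|_4\lesssim|\p^\alpha\psi|_4$, so $\|\p^\alpha W\|_\G^2\lesssim\J_s$ as well. With \eqref{G2} this gives the first estimate.

For the second we use induction on $\alpha_2$. Let $Z=\p^\beta W$ with $|\beta|=s-4$. It suffices to show
\begin{equation}\label{normal}
\|\p_2Z(t)\|_\G^2\lesssim\sum_{\mu=0,1}\|\p_\mu Z(t)\|_\G^2+\|LZ(t)\|_4^2+\J_s(t).
\end{equation}
Choose a cutoff $\chi(y_2)$ that vanishes near $0$ and equals one wherever $|Dy_2|\geq c/2$. Theorem \ref{basic}, applied to $(\chi\p_2Z,0)$, bounds $\|\chi\p_2Z\|_\G^2$ by $\J_s$.

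Where $|Dy_2|\le c/2$, the first and third equations in \eqref{cL} can be solved for $\p_2P$ and $\p_2\theta_2$, while $\omega$ gives $\p_2\theta_1$ and $\p_2\sigma$. So it remains to bound the quantity $\omega[Z]$ formed from $BZ$. We have
\[
\|\omega[Z]\|_\G\lesssim\sum_{\mu=0}^2\sum_{R\in\mathcal R_3}\|R\,\omega[\p_\mu Z]\|_0+\|Z\|_4 .
\]
The terms with $\mu=0,1$ are $\lesssim\|\p_\mu Z\|_\G$. The terms with $\mu=2$ are bounded by \eqref{vort}, applied to $B\p_2Z$. This proves \eqref{normal}.
\end{proof}

\subsection{Proof of Theorem \ref{lin}}

\step1 \emph{Uniqueness and the tame estimate.} Theorem \ref{basic}, \eqref{G1}, \eqref{G3}, and Gr\"onwall's inequality give $\|W\|_\G+|\psi|_4\lesssim\|F\|_{H^4}$. In particular, flat solutions are unique.

Apply Lemma \ref{high} with $b_0=0$, and let $X_j=\|W\|_{H^j}+\|\psi\|_{H^{j+1}}$, the norms being taken up to time $t$. Expand the commutators by the Leibniz rule. In the time integrals, the highest-order terms are good derivatives of $W$ of order $s+1$, traces of order $s$, and derivatives of $\psi$ of order $s+1$. By \eqref{G1} they contribute $C_s\int_0^t\E_s$. The highest-order terms in $\|L\p^\beta W(t)\|_4$ are covered by the first estimate in \eqref{high1}.

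All other terms are bounded by $\|F\|_{H^{s+1}}$, or by $(1+\|b\|_{H^i})X_j$ with $j\le s$ and $i+j\le s+r$, for a fixed $r$. By interpolation these products are $\lesssim X_s+\|b\|_{H^{s+r}}X_0$. Since $X_s^2\lesssim\int_0^t\E_s$, Gr\"onwall's inequality gives \eqref{tame}.

\step2 \emph{Reduction to the boundary.} We work with $V$ and take $\phi=P^+$, so the boundary conditions read $g=b_3\psi$ with $b_3$ smooth.

The map $(\phi,\psi)\mapsto a$ is a bijection on flat functions. Indeed, by Lemma \ref{alg}(a), $\p_ta_1-\p_1a_0$ is a strictly hyperbolic third-order operator applied to $\psi$. This determines $\psi$, and then $\phi=\int_0^t(a_0+r_0\psi)$.

Given a flat $a$, and hence $(\phi,\psi)$, solve the interior equations on each side with the single condition that the two components of $g^\pm-b_3^\pm\psi$ add up to zero. This prescribes $P+\theta_2$. The system is symmetric hyperbolic, its boundary matrix has constant rank on the boundary, and the condition is maximally dissipative. Such a problem, with smooth coefficients and flat data, has a unique flat solution \cite{Gu,Se}. We then have
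\[
g^\pm=b_3^\pm\psi+(\varsigma^\pm,-\varsigma^\pm)
\]
for a flat residual $\varsigma=(\varsigma^+,\varsigma^-)$, and we must achieve $\varsigma=0$. By linearity, it suffices to show that for $F=0$ the map $a\mapsto\varsigma$ is onto.

\step3 \emph{Approximate inverse.} Let $F=0$, and include $|\phi|_s^2$ in $\E_s$. The triple $\p^\alpha(V,\phi,\psi)$, with $\alpha$ tangential of order $s-3$, has boundary quantities $\p^\alpha a$ and $\p^\alpha(\varsigma,-\varsigma)$. The errors are $O(\E_s^{1/2})$ in $|\cdot|_3$ and $|\cdot|_4$, respectively. Repeat the proof of Lemma \ref{high} with Lemma \ref{interior} for the tangential derivatives. With Gr\"onwall's inequality this gives
\begin{equation}\label{ex1}
\E_s(t)\le C_s\big(|a|_{s,t}^2+|\varsigma|_{s+1,t}^2\big).
\end{equation}
By Lemma \ref{alg}(c), the symbol
\[
\mathcal N=-\operatorname{diag}\big(Q^\pm(\zeta,m_\pm)(m_\pm+\varrho_\pm d_\pm)\big)^{-1}\mathcal M
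\]
has degree $-1$ and is causal, as is its inverse. Lemma \ref{local} gives
\begin{equation}\label{ex2}
\sum_k[\chi_k\p^\alpha\varsigma-\mathcal N_k\chi_k\p^\alpha a]_{4,t}^2\le C\varepsilon\big([\p^\alpha a]_{3,t}^2+[\p^\alpha\varsigma]_{4,t}^2\big)+C_s\int_0^t\E_s ,
\end{equation}
where $C$ does not depend on $s$.

For flat $h$ define $\mathcal Sh=\sum_l\chi_l\mathcal N_l^{-1}\chi_lh$. Then $[\mathcal Sh]_{3,t}\lesssim[h]_{4,t}$ and
\[
\mathcal N_k\chi_k\mathcal Sh-\chi_kh=\sum_{|l-k|\le1}\Big((\mathcal N_k\mathcal N_l^{-1}-I)\chi_k\chi_l^2h+\mathcal N_k\big[\chi_k\chi_l,\mathcal N_l^{-1}\big]\chi_lh\Big).
\]
The first operator on the right is small for small $\delta$, by uniform continuity of the symbols. The second is small for large $\gamma$. Indeed, the Fourier transform of $\chi_k\chi_l$ decays rapidly, and a bounded shift of $\eta$ changes $\mathcal N_l^{-1}$ by $o(\Lambda)$ as $\gamma\to\infty$. Hence we may arrange
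\[
\sum_k[\mathcal N_k\chi_k\mathcal Sh-\chi_kh]_{4,t}^2\le\varepsilon[h]_{4,t}^2 .
\]

Take $a=\mathcal Sh$, and put $N_t(h)^2=\sum_{|\alpha|=s-3}[\p^\alpha h]_{4,t}^2$, which is equivalent to $|h|_{s+1,t}^2$. The commutator $[\p^\alpha,\mathcal S]$ is of lower order. So \eqref{ex1}--\eqref{ex2} give
\[
N_t(\varsigma-h)^2\le C\varepsilon\big(N_t(h)^2+N_t(\varsigma)^2\big)+C_s\int_0^t\big(N_{t'}(h)^2+N_{t'}(\varsigma)^2\big)dt' .
\]
Fix $\varepsilon$ small, independently of $s$. For each $s$, the map $h\mapsto h-\varsigma$ is then a contraction for the norm $\sup_te^{-\lambda t}N_t$ when $\lambda$ is large. Its Neumann series therefore converges in every $H^s$. Thus $h\mapsto\varsigma$ maps onto the flat functions. \qed

\section{Compatible Data and Smooth Solutions}\label{s7}

We correct the data by the triangular procedure of Rauch--Massey \cite{RM}.

\begin{lemma}\label{approx}
Data as in Theorem \ref{thm1} are limits in $H^{s+1}\times H^{s+3/2}$ of smooth data that are compatible to all orders.
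\end{lemma}

\begin{proof}
The $j$-th condition is the vanishing of
\[
\mathcal C_j=\p_t^j\big(p^--p^+,\ v_2^--v_1^-\p_1\varphi-\p_t\varphi\big)\big|_{t=0,\,y_2=0}.
\]
For $j\le s$, $\mathcal C_j$ depends continuously on the data, with values in $H^{s+1/2-j}$. We can make $\mathcal C_0$ vanish by changing the traces of $p^-$ and $v_2^-$. Once this is done,
\[
\mathcal C_j=G_j\,\p_2^jU_0^-+\text{terms independent of the traces of }\p_2^iU_0^-,\ i\ge j .
\]
In the variables \eqref{cL}, $G_j$ is, up to nonzero factors, the $(P,\theta_2)$ part of $H^j$. Here $H$ is the coefficient of $\p_2$ multiplied by the inverse of the coefficient of $\p_t$. The matrix $H$ is diagonalizable with kernel $\{P=\theta_2=0\}$. Hence $G_j$ has a right inverse $G_j^\dagger$, depending smoothly on the configuration.

Mollify the data and correct $\mathcal C_0$. For $j=1,\dots,s$ in turn, add to $U_0^-$ a lifting whose normal derivatives of order less than $j$ vanish on the boundary and whose $j$-th one is $-G_j^\dagger\mathcal C_j$. These corrections are smooth and tend to zero in $H^{s+1}$. For $j>s$ use
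\begin{equation}\label{corr}
-\frac{y_2^j}{j!}\,\chi(y_2/\delta_j)\,G_j^\dagger\mathcal C_j ,
\end{equation}
with $\chi$ a cutoff equal to one near $0$. Its $H^j$ norm is $O(\delta_j^{1/2})$. If $\delta_j\to0$ fast enough, the series converges in $H^\infty$ and is as small as we wish in $H^{s+1}$.
\end{proof}

\begin{proposition}\label{smooth}
Smooth, admissible, stable data that are compatible to all orders generate a smooth solution for a short time.
\end{proposition}

\begin{proof}
Replace $v_2^\pm$ by the unknown $n^\pm=v_2^\pm-\chi(y_2)(\p_t\varphi+v_1^\pm\p_1\varphi)$. The boundary conditions become linear: $n^\pm=0$ and $p^+=p^-$. Borel's lemma, followed by a flat correction, gives a smooth $(U^a,\varphi^a)$ that has the prescribed data, satisfies the boundary conditions, and makes $f^a=\mathbb L(U^a,\varphi^a)$ flat. For small $T$, it and all nearby states are basic states with $T\le T_0$.

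Let $\mathcal X$ be the space of flat increments satisfying the linear boundary conditions, and let $\mathcal Y$ be the space of flat sources. Both are tame Fr\'echet spaces, since extension and lifting operators exhibit them as tame direct summands of products of spaces $H^\infty(\R^n)$. The map $\mathbb L$ is smooth and tame from a neighborhood of $(U^a,\varphi^a)$ in $(U^a,\varphi^a)+\mathcal X$ to $\mathcal Y$.

In terms of the good unknown $W=\delta U\mp\psi\,\p_2U$, its linearization is \eqref{LP} with $b_1=\pm\p_2\mathbb L(U,\varphi)$. By Theorem \ref{lin}, the derivative is invertible throughout a neighborhood, with tame inverse. The inverse depends continuously on the state, by the resolvent identity.

A smooth tame map between tame spaces with these properties is locally invertible \cite[Theorems II.3.1.1 and III.1.1.1]{Ha}. As $f^a$ is flat, $(1-\chi(t/\delta))f^a\to f^a$ in $\mathcal Y$ when $\delta\to0$. So this source is attained for small $\delta$, and it vanishes near $t=0$.
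\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s8}

\step1 \emph{A priori estimate.} Let $(U,\varphi)$ be a smooth solution that is a basic state, with $T\le T_0$. Apply Lemma \ref{high} with $(W,\psi)=(U-\bar U,\varphi)$ and $b_0=\mp\p_2U$. We claim that, for $s\geq6$, $|\alpha|=s-3$, and $|\beta|=s-4$,
\begin{equation}\label{nl}
\|LW_\alpha\|_\G+|\B(W_\alpha,\p^\alpha\varphi)|_4\le C_s\E_s^{1/2},\qquad
\|L\p^\beta W\|_4\le C_s\big(\|W\|_s+|\varphi|_{s+1}\big),
\end{equation}
where the boundary term is present only for $\alpha_2=0$. Here $C_6$ depends only on $K$. For $s\geq7$, $C_s$ depends also on $\sup\E_{s-1}$.

Apply $\p^\alpha$ to the equations. The term containing $\p^\alpha\p\varphi$ is cancelled by $L(b_0\p^\alpha\varphi)$. So $LW_\alpha$ is a sum of products of derivatives of $(U,\p\varphi)$ of total order $s-2$, with coefficients smooth in $(U,\p\varphi)$. Each product contains a derivative of $U$. The factors have order at most $s-3$ in $U$ and at most $s-4$ in $\p\varphi$.

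Apply a good fourth-order operator to such a product. A factor of order $s+1$ arises only when all four derivatives fall on a factor of order $s-3$. It is then a good derivative of $U$, multiplied by a bounded function. In every other term the highest factor has order at most $s$, and we put it in $L^2$. The remaining factors have order at most $\lfloor(s+2)/2\rfloor$. They are bounded in $L^\infty$, and those involving $U$ also in $L^2_{y_2}L^\infty_{y_1}$. This follows from \eqref{K} if $s=6$, and from the bound on $\E_{s-1}$ if $s\ge7$. The same count applies to $L\p^\beta W$, where no factor exceeds order $s$.

The boundary term is
\[
\B(\p^\alpha U,\p^\alpha\varphi)\mp\p^\alpha\varphi\,\B(\p_2U,0).
\]
Its first part consists of the products $\p^{\alpha'}v_1\,\p^{\alpha-\alpha'}\p_1\varphi$ with $0<\alpha'<\alpha$. After four differentiations, at most $s$ derivatives fall on $U$ and at most $s+1$ on $\varphi$. The traces are controlled by \eqref{G1}. This proves \eqref{nl}.

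By \eqref{high1} and \eqref{nl}, $\E_s\le C_s(\|W(0)\|_{s+1}^2+|\varphi(0)|_{s+3/2}^2+\int_0^t\E_s)$. Gr\"onwall's inequality, \eqref{jets}, and induction on $s$ now give
\begin{equation}\label{apriori}
\sup_{[0,T]}\big(\|U-\bar U\|_s+|\varphi|_{s+1}\big)\le C\big(K,\ \|U_0-\bar U\|_{H^{s+1}},\ \|\varphi_0\|_{H^{s+3/2}}\big).
\end{equation}

\step2 \emph{Lifespan of smooth solutions.} Choose $K$ to exceed the initial value of the norm in \eqref{K} by one, and enlarge the compact sets slightly. By \eqref{apriori} with $s=6$ and interpolation, $(U,\varphi)(t)$ differs from its initial value by $O(t^{1/2})$ in that norm. So the conditions defining a basic state hold strictly up to a time $T$ depending only on the quantities listed in the theorem.

Up to that time, \eqref{apriori} bounds all Sobolev norms. A smooth solution on a shorter interval therefore has smooth compatible final values, and Proposition \ref{smooth} extends it. Hence it exists on $[0,T]$.

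\step3 \emph{Differences.} Let $(U,\varphi)$ and $(\tilde U,\tilde\varphi)$ be solutions in the class \eqref{class} with $s=6$, the first being a basic state. Put $\psi=\varphi-\tilde\varphi$ and $W=U-\tilde U\mp\psi\,\p_2\tilde U$. Then $W\in H^5$, and subtraction gives
\[
LW=C(U-\tilde U)\mp\psi L\p_2\tilde U,\qquad
\B(W,\psi)=\big(0,(v_1^\pm-\tilde v_1^\pm)\p_1\psi\big)-\psi\,\B(\pm\p_2\tilde U,0).
\]
Here $C$ is a smooth function of $(U,\tilde U,\p\tilde\varphi)$ times $\p\tilde U$. The bounds \eqref{class} and \eqref{G3} yield
\[
\|LW\|_\G+|\B(W,\psi)|_4\le C\big(\|W\|_\G+|\psi|_4\big).
\]
For the term containing five derivatives of $\psi$, we bound $|\psi|_5$ by \eqref{class} and put $v_1-\tilde v_1$ in $L^\infty$. Theorem \ref{basic}, Gr\"onwall's inequality, and \eqref{jets} give \eqref{lip}, and hence uniqueness.

\step4 \emph{Conclusion.} Approximate the data by Lemma \ref{approx}. The corresponding smooth solutions exist on a common interval, satisfy \eqref{apriori}, and form a Cauchy sequence by \eqref{lip}. Their limit solves \eqref{P} and satisfies \eqref{class}.

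Finally, the problem is invariant under $(U,\varphi)\mapsto(U(\lambda t,\lambda y),\lambda^{-1}\varphi(\lambda t,\lambda y_1))$. For fixed $\lambda$, sufficiently small data remain small after scaling. This gives any prescribed $T$. \qed

\section{Optimality}\label{s9}

In this section $\cL$ and $B$ are frozen at a configuration $\bar U$ with $\varphi=0$, so that $E_2=\p_2$. For a solution of \eqref{P}, put $V=B(U-\bar U)$, $\phi=P^+$, and $\psi=\varphi$. Then $F=\cL V$ and $g$ are quadratic:
\begin{equation}\label{quad}
|F|\lesssim(|V|+|\p\varphi|)\,|\p V|,\qquad |g|\lesssim(|V|+|\p\varphi|)^2 .
\end{equation}
The data will perturb only the pressure on the $+$ side, by a function $P_0$. We shall use
\[
m\,\p_\tau m=c^{-2}(Dt)\,d-(E_1t)\,e=\tfrac12\big((\p_\tau\ell_1)\ell_2+(\p_\tau\ell_2)\ell_1\big).
\]
It shows that $\p_\tau m\neq0$ for $\RE\tau>0$, and that $\p_\tau m>0$ at $\zeta=(-iz_1\eta,i\eta)$ in the stable case.

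\subsection{Proof of Theorem \ref{thm2}}

\step1 Define $\mu\in\R$ by $m_+(-iz_1,i)=i\mu$. Fix $0\le b\in C_c^\infty(1,2)$ with $b\not\equiv0$. For large $N$ put $\gamma=\log^2N$, $\lambda=N^{-s-1}/\log N$, and
\[
P_0=\lambda\,b(y_1)\,b(\gamma y_2)\cos N(y_1+\mu y_2).
\]
These data vanish near the boundary, so they are compatible, and they tend to zero in $H^{s+1}$. By \eqref{lip} with $\tilde U=\bar U$, we have $\|V\|_3+|\varphi|_4\lesssim\lambda N^4$. Hence $\|F\|_2+|g|_2\lesssim\lambda^2N^8$.

For $\eta\in[N,N+\frac12]$ and $\tau=\gamma-iz_1\eta$, let $\hat V=\int_0^{t_0}\!\int e^{-\tau t-i\eta y_1}V\,dy_1\,dt$. All norms below include $L^2$ in $\eta$. The transforms of $F$ and $g$ are $O(\lambda^2N^6)=O(\lambda/N)$, because $s\ge6$. The terms at $t=t_0$ are $O(e^{-\gamma t_0}\lambda N^4)=O(\lambda/N)$.

Eliminating $\hat\theta_1$ from \eqref{cL}, we find for $\nu=\pm m$ that $w_\nu=\hat P-\varrho d\,\hat\theta_2/\nu$ satisfies
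\begin{equation}\label{ode}
(\p_2-\nu)w_\nu=-\frac{m\,\p_\tau m}{\nu}\,\tilde P_0+O_{L^2}(\lambda/N).
\end{equation}
Here $\tilde P_0$ is the Fourier transform of $P_0$ in $y_1$ on the $+$ side, and is zero on the other side.

\step2 We have $\RE m\sim\gamma$ on both sides, and $m_+=i\mu\eta+\mu'\gamma+O(\gamma^2/N)$ with $\mu'>0$. Integrate \eqref{ode} with $\nu=m$ from $y_2=\infty$. This gives $w_m^-(0)=O(\lambda/N)$ and
\[
w_m^+(0)=\frac{\lambda\mu'}{2\gamma}\,\tilde b(\eta-N)\Big(\int e^{-\mu'x}b(x)\,dx+o(1)\Big)+O(\lambda/N).
\]
Since $|\tilde b(\eta-N)|\gtrsim1$, it follows that $\|w_m^+(0)\|\sim\lambda/\gamma$.

The boundary conditions give $w_m^\pm(0)=\hat\phi\mp f_\pm\hat\psi+O(\lambda/N)$. Subtracting, we get $\|\Delta\hat\psi\|\gtrsim\lambda/\gamma$. Because $\Delta(z_1)=0$, we have $|\Delta|\lesssim\gamma$. Hence $\|\hat\psi\|\gtrsim\lambda\gamma^{-2}$.

\step3 On the $+$ side, $w_{-m}(0)-w_m(0)=2f_+\hat\psi+O(\lambda/N)$ and $|f_+|\sim N$. So $\|w_{-m}(0)\|\gtrsim N\lambda\gamma^{-2}$. Integrate \eqref{ode} with $\nu=-m$ from $0$ to $y_2$, and average over $0<y_2<1/\gamma$. We obtain $\|w_{-m}(0)\|\lesssim\gamma^{1/2}\|\hat V\|+\lambda$. Thus $\|\hat V\|\gtrsim N\lambda\gamma^{-5/2}$.

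By the Cauchy--Schwarz inequality in $t$ and Plancherel's theorem, both norms in the statement are $\gtrsim N^{s+1+\delta}\lambda\gamma^{-5/2}=N^\delta/\log^6N$. \qed

\subsection{Proof of Theorem \ref{thm3}}

\step1 \emph{The data.} Choose an unstable configuration $\bar U'$, with $\varphi=0$, close to $\bar U$. Let $\chi_0(y)$ be a cutoff equal to one near the origin. The data $\bar U+\chi_0(\bar U'-\bar U)$ satisfy $\mathcal C_0=0$. Add the corrections \eqref{corr}, with $\delta_j=1$, for $1\le j\le2k-2$. They are smooth, compactly supported, of size $O(|\bar U'-\bar U|)$, and zero for $y_1$ near $0$, where the conditions already hold. We obtain small compatible data equal to $\bar U'$ near the origin. From now on we freeze the coefficients at $\bar U'$.

There is a covector $\zeta=(\tau,i)$ with $\RE\tau>0$ and $\Delta(\zeta)=0$. Add to the pressure on the $+$ side
\[
P_0=\kappa\,\chi_1(y)\,y_2^{2k-1}\,b(y_1/y_2).
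\]
Here $\kappa>0$ is small, $\chi_1$ is a cutoff near the origin, and $0\le b\in C_c^\infty(\R)$ is so concentrated near $0$ that
\[
c_0:=\int b(x)(ix+m_+)^{-2k-1}dx\neq0 .
\]
The function $P_0$ belongs to $H^{2k-1}$. It is a limit in that space of functions vanishing near the boundary, so compatibility is preserved.

\step2 \emph{Vanishing at the origin.} Suppose that a solution of class $C^k$ exists near the origin. Since $v_1^+\neq v_1^-$, the boundary conditions express $\p\varphi$ as a smooth function of the traces of $U^\pm$. So $\varphi\in C^{k+1}$. The data agree with $\bar U'$ to order $k$ at the origin. Induction on the total order and on the number of time derivatives shows that $V$ and $\p\varphi$ vanish there to order $k$. With $r=|(t,y)|$, \eqref{quad} gives
\begin{equation}\label{flat}
F=O(r^{2k-1}),\qquad g=O(r^{2k}).
\end{equation}

\step3 \emph{Contradiction.} For $\lambda>0$ define
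\[
Z^\pm=\pm\frac1m(\varrho d,-e,-m,0)\,G^\pm,\qquad G^\pm=(\tau t+iy_1+m_\pm y_2+\lambda)^{-2k-1}.
\]
Then $\cL Z=0$ and $|Z|\lesssim r^{-2k-1}$, uniformly in $\lambda$. On the boundary $G^+=G^-=:G$.

Let $\chi_2$ be a cutoff equal to one near the origin and supported where the solution exists. Pair $\cL V=F$ bilinearly with $\chi_2Z$ and integrate by parts, using the symmetry of $\cL$. By \eqref{flat}, the terms containing $F$ and $g$ are bounded as $\lambda\to0$. So are the terms containing derivatives of $\chi_2$. Up to these terms, the boundary integral is
\[
\int\chi_2\Big(-P^++P^-+\sum_\pm\frac{\varrho_\pm d_\pm}{m_\pm}D^\pm\psi\Big)G .
\]
Here $P^+=P^-$ and $\psi|_{t=0}=0$. One more integration by parts turns it into
\[
-\Delta(\zeta)\int\chi_2\,\psi\,\p_\lambda G+O(1)=O(1).
\]
Hence the contribution of $\{t=0\}$ must also stay bounded. But it equals
\[
\p_\tau m_+\int\chi_2P_0\,(iy_1+m_+y_2+\lambda)^{-2k-1}dy=\kappa\,c_0\,\p_\tau m_+\,\log\frac1\lambda+O(1).
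\]
This is a contradiction. \qed

\end{document}
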